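\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\pt}{\partial_t}
\newcommand{\ddt}{\frac{d}{dt}}
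\newcommand{\ini}{\mathrm{in}}
\newcommand{\tu}{\tilde u}
\newcommand{\tv}{\tilde v}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Maxey--Riley equation]{Justification and first correction of the Maxey--Riley equation for a small sphere in a Navier--Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a rigid sphere of small radius $a$ moving freely in a three-dimensional incompressible Navier--Stokes fluid with a smooth background flow. For every finite-energy weak solution, we prove that the sphere follows the Maxey--Riley equation with an error $O(a)$ relative to the size of the slip velocity. The estimate is uniform for density ratios from order one to order $a^{-2}$, and the external force may oscillate at any frequency. It therefore covers regimes in which drag, history force and added mass are comparable, and it resolves the Fax\'en correction to the drag. We also identify the leading term of the error through the Navier--Stokes equations linearized at the background flow. This shows that the rate is optimal, and that for a slowly varying slip the Basset force must in general be corrected at its own order. The proof uses a relative energy in the moving domain, with a comparison flow fitted to the weak solution by a Piola transform.
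\end{abstract}

\maketitle

\section{Introduction}

This paper concerns one small rigid sphere carried by a viscous flow. In the study of aerosols, sediments and cloud droplets, its motion is usually computed from the Maxey--Riley equation. The classical derivation of that equation discards the convective terms for the disturbance made by the sphere, without an estimate. We derive the equation from the coupled fluid--body system and determine its error.

\subsection{Model description}
The fluid has unit density and viscosity. The sphere has radius $a$, density $\vr$, centre $X(t)$, velocity $V=\dot X$ and angular velocity $\omega$. Put $m_f=\frac43\pi a^3$ and $m=\vr m_f$. On a time interval $(0,T)$ we consider
\begin{subequations}\label{FSI}
\begin{gather}
\pt u+u\cdot\nabla u-\Delta u+\nabla p=0,\quad \Div u=0\qquad\text{for }|x-X|>a,\\
u=V+\omega\times(x-X)\qquad\text{for }|x-X|=a,\\
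m\dot V=\int_{|x-X|=a}\mathbb S n+6\pi a\,g(t),\qquad
\tfrac25ma^2\dot\omega=\int_{|x-X|=a}(x-X)\times\mathbb S n .
\end{gather}
\end{subequations}
Here $x\in\R^3$, $\mathbb S=\nabla u+\nabla u^\top-p\,\mathbb I$, the normal $n$ points into the fluid, and $6\pi a g$ is an external force. A constant gravity $\fg$, corrected for buoyancy, corresponds to $g=\frac29(\vr-1)a^2\fg$.

The \emph{background flow} $v$ is a solution of the Navier--Stokes equations in $[0,T]\times\R^3$, without the sphere. We assume $v\in C^\infty([0,T];H^j(\R^3))$ for all $j$. For a path $Y$ we write $f[Y](t)=f(t,Y(t))$, and we set
\[
D_tv=\pt v+v\cdot\nabla v,\quad v_6=v+\tfrac{a^2}{6}\Delta v,\quad v_{10}=v+\tfrac{a^2}{10}\Delta v,\quad
D^{1/2}f(t)=\ddt\int_0^t\frac{f(t')\,dt'}{\sqrt{\pi(t-t')}} .
\]
After division by $6\pi a$, the \emph{Maxey--Riley equation} reads
\begin{equation}\label{MR}
\frac{2\vr a^2}{9}\ddot Y=g+\frac{2a^2}{9}D_tv[Y]-\frac{a^2}{9}\ddt\big(\dot Y-v_{10}[Y]\big)-\big(1+aD^{1/2}\big)\big(\dot Y-v_6[Y]\big).
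\end{equation}
After $g$, the terms on the right are the force of the undisturbed flow, the added mass, the Stokes drag and the Basset history force. The terms with $\Delta v$ are the Fax\'en corrections.

The relaxation time of the sphere is
\[
\tau=\frac{m+m_f/2}{6\pi a}=\frac{(2\vr+1)a^2}{9}.
\]
We fix $M\ge1$ and assume that, for some $\eps>0$,
\begin{equation}\label{par}
\vr\ge M^{-1},\qquad \tau\le M,\qquad \tau+\|g\|_{L^2(0,T)}\le M\eps,\qquad \eps\le M\sqrt\tau .
\end{equation}
The number $\eps$ will bound the slip velocity $W=V-v[X]$. Under gravity one may take $\eps=\tau$. This is of order $a^2$ for a fixed density, and of order one for heavy particles with $\vr\sim a^{-2}$.

\subsection{Literature Review}
The history force goes back to Boussinesq and Basset \cite{Bas}. Equation \eqref{MR} was obtained by Maxey--Riley \cite{MR} and Gatignol \cite{Gat}, and the unsteady Fax\'en formula behind it is due to Mazur--Bedeaux \cite{MB}. In these works the disturbance is assumed to solve the unsteady Stokes equations. The effect of the omitted terms has been computed by formal asymptotics: see Saffman \cite{Saf} for shear flows, Sano \cite{San} and Lovalenti--Brady \cite{LB} for unsteady translation, and Candelier--Mehlig--Magnaudet \cite{CMM} for linear flows. For a body in a steady uniform stream, the small Reynolds number expansion was made rigorous in \cite{FHW}. The well-posedness of \eqref{MR}, taken as a model, is studied in \cite{FH,CS}.

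Global weak solutions of the fluid--body system in $\R^3$ were constructed by Serre \cite{Ser}. Their limit for a vanishing radius has received much attention. Lacave--Takahashi \cite{LT}, He--Iftimie \cite{HI} and Feireisl--Roy--Zarnescu \cite{FRZ} give conditions under which small bodies do not affect the limit flow. Bravin--Ne\v{c}asov\'a \cite{BN} show that a sufficiently heavy small body keeps its initial velocity, and many such bodies produce a Brinkman force \cite{BFRZ1}. Closest to our setting, Bravin--Feireisl--Roy--Zarnescu \cite{BFRZ2} describe the limit of the trajectories of small balls when the background flow is smooth. For inertial spheres in a quasi-static Stokes fluid, where there is no history force, see H\"ofer--Mecherbet--Schubert \cite{HMS}.

These limit theorems concern the leading order. To our knowledge, the history force, the added mass and the Fax\'en correction have not been derived from \eqref{FSI}, and no error estimate for \eqref{MR} was known.

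\subsection{Main results}
The initial velocity is that of the background flow, modified near the sphere so as to be rigid on it. An initial slip of size $\tau$ and a bounded initial spin are allowed; see Assumption \ref{ass}.

\begin{theorem}[Justification, proved in Section \ref{sec:MR}]\label{thm:main}
There are $a_0,C>0$, depending only on $v$, $T$ and $M$, with the following property. Let $a\le a_0$, and let \eqref{par} and Assumption \ref{ass} hold. Take any weak solution of \eqref{FSI} in the sense of Definition \ref{def:weak}, and let $Y$ be the solution of \eqref{MR} with the same initial position and velocity. Then $\|W\|_{L^2(0,T)}\le C\eps$ and
\[
\|X-Y\|_{L^\infty(0,T)}+\|\dot X-\dot Y\|_{L^2(0,T)}\le C\,a\,\eps .
\]
\end{theorem}

\begin{remark}
No regularity of $g$ is required. If $\vr$ is fixed and $g$ oscillates at a frequency $\Omega$ with $1\ll\Omega\le a^{-2}$, the history force has relative size $a\sqrt\Omega$, which is much larger than the relative error $a$. At $\Omega=a^{-2}$ the drag, the history force and the added mass are all of leading order. On the other hand, the theorem does not distinguish $v_{10}$ from $v$, or $D_tv[Y]$ from $\ddt v[Y]$, in \eqref{MR}. These differences lie below the error.
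\end{remark}

The next statement contains Maxey's formula for the inertial drift \cite{Max}, together with Fax\'en's law.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm:main}, the following hold.
\begin{enumerate}
\item[(i)] If $\vr$ is fixed and $g=\frac29(\vr-1)a^2\fg$, then
\[
\Big\|V-v[X]-a^2\Big(\tfrac29(\vr-1)\big(\fg-D_tv[X]\big)+\tfrac16\Delta v[X]\Big)\Big\|_{L^2(0,T)}\le Ca^3|\log a|^{1/2}.
\]
\item[(ii)] If $\tau$, $g$, $X(0)$ and $V(0)$ are fixed and $a\to0$, then $X$ converges in $H^1(0,T)$ to the solution of $\tau\ddot X_0=g+v[X_0]-\dot X_0$ with the same data.
\end{enumerate}
\end{corollary}

When the slip varies on times of order one, the history term in \eqref{MR} has the same size $a\eps$ as the error. Our second result shows that this is a defect of the equation. We give a short form here and the precise one in Theorem \ref{thm:full}.

\begin{theorem}[First correction]\label{thm:corr}
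Suppose that the trajectories and the normalized slips converge as $a\to0$, as they do in both cases of Corollary \ref{cor}. Then $X$ satisfies \eqref{MR} with an additional term $a\eps\,\cU+o(a\eps)$ on the right, in the sense of distributions. The function $\cU$ is determined by the Navier--Stokes equations linearized at $v$, with a point force and a stresslet on the limit trajectory. It is nonzero in general, and then the rate in Theorem \ref{thm:main} is attained.
\end{theorem}

\subsection{Technical Discussions}
Our starting point is the method of Liu--Mitra--Ne\v{c}asov\'a \cite{LMN} for singular limits of a compressible fluid bounded by an elastic plate; see also \cite{GGP,SS}. They carry the regular solution to the domain of the weak solution by a Piola transform, which preserves the divergence constraint, and insert the result into a relative energy inequality. In our problem the two domains are not diffeomorphic, since the background flow has no hole. We therefore use a map that collapses the ball to its centre. Written with the adjugate matrix, the Piola transform still makes sense for this map. As in \cite{LMN}, the test function is built on the geometry of the weak solution, so we never compare flows around two different spheres.

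We add to this test function the solution of the linear fluid--body problem along the true trajectory. The remaining error is then $O(a\eps)$ in the energy norm. This controls the velocity of the sphere only up to $a^{1/2}\eps$, because a ball has capacity of order $a$. We recover the missing factor $a^{1/2}$ by testing with the flow of an oscillating sphere. This is the reciprocal theorem used formally in \cite{MR,LB}.

The symmetry $y\mapsto-y$ about the centre of the sphere is used throughout. The disturbance due to the local strain can have far more energy than the one due to the slip, but it is odd and decays faster. Moreover, only the odd part of the convective stress exerts a force, and this removes a logarithmic divergence.

\subsection{Outline}
Section \ref{sec:pre} collects notation, explicit Stokes flows and the Piola transform. Theorem \ref{thm:main} and Corollary \ref{cor} are proved in Section \ref{sec:MR}. Section \ref{sec:corr} identifies the correction and evaluates it for a fluid at rest. The relative energy inequality is proved in Appendix \ref{app}.

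\section{Preliminaries}\label{sec:pre}

\subsection{Function spaces and auxiliary results}
Constants $C$ depend only on $v$, $T$ and $M$, and $a$ is small. By \eqref{par},
\begin{equation}\label{sizes}
a^2\le 9\tau\le C\eps,\qquad \eps\le C\sqrt\tau\le C,\qquad C^{-1}a\tau\le m\le Ca\tau,\qquad m_f\le Cm .
\end{equation}
For $y\in\R^3$ put $r=|y|$ and $\varpi=\min\{r,1\}$. Let $B_R=\{r<R\}$ and $B=B_a$. Mean values are denoted by $\langle\cdot\rangle_B$ and $\langle\cdot\rangle_{\partial B}$. The even and odd parts of a vector or tensor field are $f^\pm(y)=\frac12(f(y)\pm f(-y))$. We write $\|\cdot\|$ for the norm of $L^2(\R^3)$ and $(\cdot,\cdot)$ for its pairing, which is bilinear also for complex fields. The Leray projection is $\bP$. Set
\[
\cV=\{\phi\in H^1(\R^3;\R^3):\ \Div\phi=0,\ \phi=\phi_B+\omega_\phi\times y\text{ on }B\text{ for some }\phi_B,\omega_\phi\in\R^3\}.
\]
Let $\cH$ be the closure of $\cV$ in $L^2$, with the product $(\phi,\psi)_\vr=(\phi,\psi)+(\vr-1)\int_B\phi\cdot\psi$. Even and odd fields are orthogonal for this product and for $(\nabla\phi,\nabla\psi)$. Hardy's inequality gives
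\begin{equation}\label{hardy}
\|\phi\|_{L^2(B_{3a})}\le Ca\|\nabla\phi\|,\qquad \|r^{-3/4}\phi\|\le C\|\phi\|_{H^1}\qquad(\phi\in H^1),
\end{equation}
and therefore
\begin{equation}\label{trace}
|\phi_B|\le Ca^{-1/2}\|\nabla\phi\|,\qquad m|\phi_B|^2+\|\phi\|^2\le C\|\phi\|_\vr^2\qquad(\phi\in\cV).
\end{equation}
We also set $\cB(f_1,f_2,f_3)=\int(f_1\cdot\nabla f_2)\cdot f_3=\int(f_3\otimes f_1):\nabla f_2$.

For a Banach space $Z$, the symbol $\|f\|_{L^pZ}$ denotes the norm of $\exp(-t)f$ in $L^p(0,\infty;Z)$. For $Z=\R^3$ we write $\|f\|_{L^p_t}$. Functions given on $(0,T)$ are extended by zero unless stated otherwise, and for them the weight is immaterial. The Laplace transform in time is $\hat f(s)$. We always take $\re s\ge1$ and $\lambda=\sqrt s$, so that $|\lambda|\ge1$ and $\re\lambda\ge|\lambda|/2$. The three terms of $P(s)=1+a\lambda+\tau s$ lie in one quadrant, whence
\begin{equation}\label{P}
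|P(s)|\ge\tfrac12\big(1+a|\lambda|+\tau|s|\big).
\end{equation}
The kernel of $(s-\Delta)^{-1}\bP$ is
\[
\cO_\lambda=\frac{\exp(-\lambda r)}{4\pi r}\mathbb I+\nabla^2\frac{1-\exp(-\lambda r)}{4\pi\lambda^2r}.
\]
It is even, and differentiation of the formula gives
\begin{equation}\label{oseen}
|\cO_\lambda|+r|\nabla\cO_\lambda|\le Cr^{-1}(1+|\lambda|r)^{-2}.
\end{equation}

The next lemma describes Stokes' flow around an oscillating sphere. Identity \eqref{faxen} is the formula of \cite{MB}.

\begin{lemma}\label{lem:phi}
Let $H=\frac32$ on $B$ and $H=\frac{3a}{2r}\exp(-\lambda(r-a))$ outside $B$. Define a matrix field by $\phi_\lambda\xi=\bP(H\xi)$ for $\xi\in\R^3$. Then $\phi_\lambda$ is even, $\phi_\lambda=\mathbb I$ on $B$, and every solenoidal $\psi\in H^1$ satisfies
\begin{equation}\label{faxen}
s(\psi,\phi_\lambda\xi)+(\nabla\psi,\nabla\phi_\lambda\xi)=6\pi a\,\xi\cdot\Big((1+a\lambda)\langle\psi\rangle_{\partial B}+\frac{a^2s}{3}\langle\psi\rangle_B\Big).
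\end{equation}
Moreover, $|\phi_\lambda|\le C$ and
\begin{equation}\label{phibounds}
|\nabla\phi_\lambda|\le \frac{Ca(1+a|\lambda|)}{r^2(1+r)^2},\qquad \|\nabla\phi_\lambda\|^2\le Ca(1+a|\lambda|).
\end{equation}
For fixed $s$, we have $\nabla\phi_\lambda/(6\pi a)\to\nabla\cO_\lambda$ pointwise in $\R^3\setminus\{0\}$ as $a\to0$.
\end{lemma}

\begin{proof}
We have $\phi_\lambda=H\mathbb I-\nabla(Qy)$ with $Q(r)=r^{-3}\int_0^rH(\rho)\rho^2\,d\rho$. On $B$ we have $Q=\frac12$, so $\phi_\lambda=\mathbb I$ there. In the sense of distributions,
\[
(s-\Delta)H=\tfrac32s\,\mathbf 1_B+\tfrac{3}{2a}(1+a\lambda)\,\delta_{\partial B},
\]
which gives \eqref{faxen}. Since $rQ'=H-3Q$, we have $|\nabla\phi_\lambda|\le C(|H'|+|H|/r+|Q|/r)$. For $r>a$,
\[
|H'|+|H|/r\le Car^{-2}(1+|\lambda|r)\exp(-|\lambda|(r-a)/2),\qquad |Q|\le Car^{-3}\varpi^2 .
\]
The first bound in \eqref{phibounds} follows, because $1+|\lambda|r\le(1+a|\lambda|)(1+|\lambda|(r-a))$. The second follows from $\|\nabla\phi_\lambda\xi\|\le|\xi|\|\nabla H\|$. Finally, $H/(6\pi a)\to\exp(-\lambda r)/(4\pi r)$, and the corresponding limits of $H'$ and $Q$ give the last assertion.
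\end{proof}

We also need the classical flow around a sphere in pure strain \cite{KK}. For a symmetric trace-free matrix $A$, let $\Sigma_A=Ay$ on $B$ and
\[
\Sigma_A=\frac{a^5}{r^5}Ay+\frac52\Big(\frac{a^3}{r^3}-\frac{a^5}{r^5}\Big)\frac{(y\cdot Ay)\,y}{r^2}\qquad\text{for }r>a.
\]
This field is solenoidal, belongs to $H^1$, and satisfies
\begin{equation}\label{strain}
(\nabla\Sigma_A,\nabla\psi)=5\int_{\partial B}An\cdot\psi\qquad\text{for all solenoidal }\psi\in H^1.
\end{equation}

\subsection{Geometric settings and the Piola transform}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The map $\Psi(y)=\chi(r/a)y$ sends $B$ to the origin and is the identity outside $B_{2a}$. For smooth $\psi$ define
\[
\cP\psi=\operatorname{adj}(\nabla\Psi)\,\psi\circ\Psi,\qquad L\psi=\psi-\cP\psi,\qquad \{\psi\}=\sup_{B_{2a}}\big(|\psi|+a|\nabla\psi|\big).
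\]

\begin{lemma}\label{lem:piola}
If $\Div\psi=0$, then $L\psi$ is solenoidal, equals $\psi$ on $B$ and vanishes outside $B_{2a}$. Furthermore, $(L\psi)^\pm=L(\psi^\pm)$ and $\{L\psi\}\le C\{\psi\}$.
\end{lemma}

\begin{proof}
The Piola identity $\Div\cP\psi=\det(\nabla\Psi)\,(\Div\psi)\circ\Psi$ holds for every smooth map, invertible or not. The other statements hold because $\Psi$ is odd, $\Psi(B_{2a})\subset B_{2a}$, $\nabla\Psi=0$ on $B$, and $|\nabla\Psi|+a|\nabla^2\Psi|\le C$.
\end{proof}

We work in the frame of the sphere and set
\[
\tu(t,y)=u(t,X+y),\quad \tv(t,y)=v(t,X+y),\quad c=v[X],\quad b=\tv-c,\quad \beta=-Lb .
\]
The velocity $u$ is extended into the ball by the rigid motion. The transformed background flow $\tv+\beta=c+\cP b$ belongs to $\cV$ and equals $c$ on $B$. By Taylor's formula,
\begin{equation}\label{beta}
\begin{gathered}
|b^-|\le C\varpi,\qquad |b^+|\le C\varpi^2,\qquad |\dot c|\le C(1+|W|),\\
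\{\beta^-\}+a^{-1}\{\beta^+\}\le Ca,\qquad \{\pt\beta^-\}+a^{-1}\{\pt\beta^+\}\le Ca(1+|W|).
\end{gathered}
\end{equation}

\section{Relative Energy and the Maxey--Riley Equation}\label{sec:MR}

We first specify the data and the notion of solution. The initial position is $X_\ini$, the initial velocity field in the moving frame is $\tu_\ini$, and $V_\ini=(\tu_\ini)_B$.

\begin{assumption}\label{ass}
We have $\tu_\ini\in\cV$. The disturbance $\zeta=\tu_\ini-\tv(0)$ vanishes outside $B_{2a}$, and
\[
\|\nabla\zeta^+\|\le Ma^{1/2}\tau,\qquad \|\nabla\zeta^-\|\le Ma^{3/2}.
\]
\end{assumption}

For example, one can take $\zeta=L(W_\ini+\omega_\ini\times y-b(0))$ with $|W_\ini|\le\tau$ and $|\omega_\ini|\le1$, if $M$ is large in terms of $v$. By \eqref{hardy}, the assumption implies
\begin{equation}\label{zeta}
\|\zeta^+\|_{L^1}\le Ca^3\tau,\qquad \|\zeta^-\|_{L^1}\le Ca^4 .
\end{equation}

\begin{definition}\label{def:weak}
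A \emph{weak solution} of \eqref{FSI} is a field $\tu\in C_w([0,T];\cH)\cap L^2(0,T;\cV)$, together with $V=\tu_B$ and $X=X_\ini+\int_0^tV$, such that $\tu(0)=\tu_\ini$,
\begin{equation}\label{weak}
\ddt(\tu,\phi)_\vr+(\nabla\tu,\nabla\phi)=\cB(\tu-V,\phi,\tu)+6\pi a\,g\cdot\phi_B\qquad\text{for all }\phi\in\cV,
\end{equation}
and for all $t\in[0,T]$,
\begin{equation}\label{energy}
\tfrac12\|\tu(t)\|_\vr^2+\int_0^t\|\nabla\tu\|^2\le\tfrac12\|\tu_\ini\|_\vr^2+6\pi a\int_0^tg\cdot V .
\end{equation}
\end{definition}

The ball contributes nothing to the convective term in \eqref{weak}, so no density appears there. Such solutions are obtained by the Galerkin method, as in \cite{Ser}. We do not need them to be unique.

\subsection{Target equation}
Let $Y\in H^1(0,T)$ with $Y(0)=X_\ini$. Extend $v_6[Y]$ and $v_{10}[Y]$ by their values at $T$, and define $\cM[Y]$ by
\begin{equation}\label{M}
P\,\widehat{\cM[Y]}=\tau V_\ini+\hat g+(1+a\lambda)\widehat{v_6[Y]}+\frac{a^2}{9}\Big(s\,\widehat{v_{10}[Y]}-v_{10}(0,X_\ini)\Big)+\frac{2a^2}{9}\widehat{D_tv[Y]} .
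\end{equation}
By \eqref{sizes} and \eqref{P}, the multipliers $1/P$, $(1+a\lambda)/P$ and $a^2s/P$ are analytic and uniformly bounded. They therefore act causally, and $\cM[Y]$ on $(0,T)$ does not depend on the extensions. Since $D^{1/2}$ has symbol $\lambda$, equation \eqref{MR} with data $(X_\ini,V_\ini)$ is the equation $\dot Y=\cM[Y]$ on $(0,T)$. We take this as its meaning.

\begin{lemma}\label{lem:stab}
Equation \eqref{MR} has a unique solution $Y\in H^1(0,T)$. For every $Z\in H^1(0,T)$ with $Z(0)=X_\ini$,
\[
C^{-1}\|\dot Z-\cM[Z]\|_{L^2(0,T)}\le\|\dot Z-\dot Y\|_{L^2(0,T)}\le C\|\dot Z-\cM[Z]\|_{L^2(0,T)}.
\]
\end{lemma}

\begin{proof}
Let $|f|_\sigma=\|\exp(-\sigma t)f\|_{L^2(0,T)}$ for $\sigma\ge1$. Causality and Plancherel's theorem on the line $\re s=\sigma$ give
\[
|\cM[Z_1]-\cM[Z_2]|_\sigma\le C|Z_1-Z_2|_\sigma\le C\sigma^{-1}|\dot Z_1-\dot Z_2|_\sigma .
\]
For $\sigma$ large, the map $\dot Z\mapsto\cM[Z]$ is a contraction with constant $\frac12$. Both assertions follow.
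\end{proof}

\subsection{Relative energy inequality}
Define the disturbance $w=\tu-\tv$ and its admissible part $k=w-\beta\in\cV$. Note that $k_B=W$ and $\tu-V=w+b-W$. Set
\begin{gather*}
F=6\pi a\,g-(m-m_f)\dot c,\qquad \ell(\phi)=F\cdot\phi_B-(\pt\beta,\phi)-(\nabla\beta,\nabla\phi),\\
\bT=w\otimes(w+b-W)+b\otimes w .
\end{gather*}
The following proposition is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:REI}
For every $\phi\in\cV$,
\begin{equation}\label{keq}
\ddt(k,\phi)_\vr+(\nabla k,\nabla\phi)=\ell(\phi)+\int\bT:\nabla\phi .
\end{equation}
If $K\in H^1(0,T;\cH)\cap L^\infty(0,T;\cV)$ and $e=k-K$, then for all $t\in[0,T]$,
\begin{equation}\label{REI}
\begin{aligned}
\tfrac12\|e(t)\|_\vr^2+\int_0^t\|\nabla e\|^2\le\tfrac12\|e(0)\|_\vr^2&+\int_0^t\Big(\ell(e)-(\pt K,e)_\vr-(\nabla K,\nabla e)\Big)\\
&+\int_0^t\Big(\cB(w+b-W,e,K+\beta)+\cB(w,e,b)\Big).
\end{aligned}
\end{equation}
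\end{proposition}

\subsection{Uniform bounds}
A field $\phi\in\cV$ that vanishes outside $B_{2a}$ satisfies $\|\phi\|_\vr\le C\sqrt\tau\|\nabla\phi\|$, by \eqref{hardy}. Applied to $k^\pm(0)=\zeta^\pm-\beta^\pm(0)$, this gives
\begin{equation}\label{k0}
\|k^+(0)\|_\vr\le Ca^{1/2}\tau^{3/2},\qquad \|k^-(0)\|_\vr\le Ca^{3/2}\tau^{1/2}.
\end{equation}

\begin{lemma}\label{lem:W}
We have $|W|\le C$ on $[0,T]$.
\end{lemma}

\begin{proof}
Take $K=0$ in \eqref{REI}. By \eqref{trace} and \eqref{beta},
\[
|\ell(k)|\le Cm(1+|W|^2)+C\big(a^{1/2}|g|+a^{3/2}+a^{7/2}|W|\big)\|\nabla k\| .
\]
Moreover, $\|w\|+\|w+b-W\|_{L^2(B_{2a})}\le C(\|k\|_\vr+a^{5/2})$. As $b$ and $\beta$ are bounded, the two trilinear terms are at most $C(\|k\|_\vr+a^{5/2})\|\nabla k\|$. The sum of the integrands on the right of \eqref{REI} is thus bounded by
\[
\tfrac12\|\nabla k\|^2+C\big(\|k\|_\vr^2+a|g|^2+m\big).
\]
We have $a\|g\|_{L^2(0,T)}^2+\|k(0)\|_\vr^2\le Ca\tau\le Cm$. Gronwall's lemma gives $m|W|^2\le C\|k\|_\vr^2\le Cm$.
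\end{proof}

\subsection{Construction of the test function}
For $t>T$ put $g=0$ and $\tv(t)=\tv(T)$. This extends $c$, $b$, $\beta$ and $\ell$. From now on, $K$ is the solution on $(0,\infty)$ of the linear problem
\begin{equation}\label{Keq}
\ddt(K,\phi)_\vr+(\nabla K,\nabla\phi)=\ell(\phi)\quad(\phi\in\cV),\qquad K(0)=k(0).
\end{equation}
The linear disturbance $h=K+\beta$ satisfies $h(0)=\zeta$ and
\begin{equation}\label{heq}
\ddt\Big((h,\phi)+(\vr-1)\int_B(K+c)\cdot\phi\Big)+(\nabla h,\nabla\phi)=6\pi a\,g\cdot\phi_B\quad(\phi\in\cV).
\end{equation}

\begin{lemma}\label{lem:lin}
The field $K$ is admissible in Proposition \ref{prop:REI}, and
\begin{gather*}
\|\nabla h^+\|_{L^2L^2}\le Ca^{1/2}\eps,\qquad \|K_B\|_{L^2_t}\le C\eps,\qquad \|\nabla h^+\|_{L^\infty L^2}\le Ca^{1/2},\\
\|h^-\|_{L^2H^1}+\|h^-\|_{L^\infty H^1}\le Ca^{3/2}.
\end{gather*}
\end{lemma}

\begin{proof}
Problem \eqref{Keq} splits into its even and odd parts, and the following computations are justified by Galerkin approximation. By \eqref{hardy}, \eqref{trace}, \eqref{beta} and Lemma \ref{lem:W},
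\[
|\ell(\phi^+)|\le Ca^{1/2}(|g|+\tau)\|\nabla\phi^+\|,\qquad |\ell(\phi^-)|\le Ca^{3/2}\|\nabla\phi^-\| .
\]
Testing with $K^\pm$ and using \eqref{k0}, we obtain
\[
\|\nabla K^+\|_{L^2L^2}\le Ca^{1/2}\eps,\qquad \|K^-\|_{L^\infty\cH}+\|\nabla K^-\|_{L^2L^2}\le Ca^{3/2}.
\]
The field $\beta$ obeys the same bounds, and \eqref{trace} controls $K_B$. Next we test with $\pt K^\pm$:
\[
\|\pt K^\pm\|_\vr^2+\frac12\ddt\|\nabla h^\pm\|^2=F\cdot\pt(K^\pm)_B-(\pt\beta^\pm,\pt K^\pm)+(\nabla h^\pm,\nabla\pt\beta^\pm).
\]
The right side vanishes for $t>T$. For $t<T$ we have $\|\pt\beta\|_{H^1}\le Ca^{3/2}$. The force $F$ occurs only in the even part, and $m^{-1}\int_0^T|F|^2\le Cm^{-1}(a^2\tau+m^2)\le Ca$. Young's inequality, Gronwall's lemma and Assumption \ref{ass} give the bounds for $\nabla h^\pm$ in $L^\infty L^2$. They also give $\pt K\in L^2(0,T;\cH)$.
\end{proof}

These energy bounds do not express that $h$ is concentrated near the sphere. The next lemma does.

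\begin{lemma}\label{lem:decay}
We have $\|h^+\|_{L^2L^2}\le Ca\eps$ and $\|\varpi h^-\|_{L^2L^2}\le Ca^3\le Ca\eps$.
\end{lemma}

\begin{proof}
For solenoidal $\psi\in H^1$ set $\Lambda^\pm(\psi)=s(\hat h^\pm,\psi)+(\nabla\hat h^\pm,\nabla\psi)$. By \eqref{heq},
\begin{equation}\label{ext}
\Lambda^\pm(\psi)=(\zeta^\pm,\psi)\qquad\text{if }\psi=0\text{ on }B.
\end{equation}
For smooth solenoidal $\psi$, Lemma \ref{lem:piola} and \eqref{hardy} give
\begin{equation}\label{loc}
|\Lambda^\pm(L\psi)|\le Ca^{1/2}(1+a^2|s|)\|\nabla\hat h^\pm\|\,\{\psi^\pm\}.
\end{equation}
We write $\psi=L\psi+\cP\psi$ and apply \eqref{ext} to $\cP\psi$. This yields
\[
|\Lambda^\pm(\psi)|\le C(1+a^2|s|)\,N^\pm(s)\,\{\psi^\pm\},\qquad N^\pm(s)=a^{1/2}\|\nabla\hat h^\pm\|+\frac{\|\zeta^\pm\|_{L^1}}{1+a^2|s|}.
\]
By Lemma \ref{lem:lin} and \eqref{zeta}, the $L^2$ norms of $N^+$ and $N^-$ on the line $\re s=1$ are at most $Ca\eps$ and $Ca^2$.

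Take $\psi=\cO_\lambda*\varphi$ with $\varphi\in C_c^\infty(\{r>3a\})$. Then $\Lambda^\pm(\psi)=(\hat h^\pm,\varphi)$. By \eqref{oseen} and the inequality $\{\psi^-\}\le Ca\sup_{B_{2a}}|\nabla\psi|$,
\[
\{\psi^+\}\le C\int\frac{|\varphi|}{r(1+|\lambda|r)^2},\qquad \{\psi^-\}\le Ca\int\frac{|\varphi|}{r^2(1+|\lambda|r)^2}.
\]
For $r\ge a$ we have $(1+a|\lambda|)/(1+r|\lambda|)\le C/(1+r)$. Hence, for $r>3a$,
\[
|\hat h^+(s,y)|\le\frac{CN^+(s)}{r(1+r)^2},\qquad |\hat h^-(s,y)|\le\frac{CaN^-(s)}{r^2(1+r)^2}.
\]
Plancherel's theorem proves the claim outside $B_{3a}$. Inside $B_{3a}$ it follows from \eqref{hardy} and Lemma \ref{lem:lin}.
\end{proof}

\begin{proposition}\label{prop:e}
On $(0,T)$, the error $e=k-K=w-h$ satisfies
\[
\|e\|_{L^\infty L^2}+\|\nabla e\|_{L^2L^2}\le Ca\eps .
\]
In particular, $\|W\|_{L^2(0,T)}\le C\eps$.
\end{proposition}

\begin{proof}
By \eqref{Keq}, only the trilinear terms remain on the right of \eqref{REI}. They are bounded by
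\[
C\|\nabla e\|\Big(\|e\|_{L^3}\|h\|_{L^6}+\|e\|+\|\varpi h\|+\|h\|_{L^4}^2+|W|\,\|h\|\Big).
\]
The first term in the bracket is at most $C\|e\|^{1/2}\|\nabla e\|^{1/2}$ by Lemma \ref{lem:lin}. The third is $O(a\eps)$ in $L^2(0,T)$ by Lemma \ref{lem:decay}. So is the fourth, because
\[
\|h^-\|_{L^4}^2\le Ca^3,\qquad \|h^+\|_{L^4}^2\le C\|h^+\|^{1/2}\|\nabla h^+\|^{3/2}\le Ca^{1/2}\|h^+\|^{1/2}\|\nabla h^+\|^{1/2}.
\]
For the last term we use $|W|\le C$ on the even part of $h$ and $W=K_B+e_B$ on the odd part:
\[
|W|\,\|h\|\le C\|h^+\|+Ca^{3/2}|K_B|+Ca\|\nabla e\| .
\]
For small $a$ the final summand is absorbed on the left of \eqref{REI}, and the other two are $O(a\eps)$ in $L^2(0,T)$. Young's inequality and Gronwall's lemma give the estimate of $e$. The bound for $W=K_B+e_B$ follows from \eqref{trace}.
\end{proof}

\subsection{The force exerted by the convective terms}
On $(0,T)$ we split $\bT=\bT_1+\bT_2+\bT_3$, where
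\begin{gather*}
\bT_1=w\otimes b+b\otimes w-(e+h^+)\otimes W,\\
\bT_2=e\otimes h+h\otimes e+h\otimes h-h^-\otimes W,\qquad \bT_3=e\otimes e .
\end{gather*}
All three tensors are extended by zero for $t>T$.

\begin{lemma}\label{lem:T}
We have
\[
\|r^{-3/4}\bT_1^-\|_{L^2L^2}\le Ca\eps,\qquad \|r^{-3/4}\mathbf 1_{r>a}\bT_2^-\|_{L^2L^2}\le Ca^{5/4}\eps,\qquad \|\bT_3\|_{L^{4/3}L^2}\le Ca^2\eps^2 .
\]
\end{lemma}

\begin{proof}
The terms of $\bT_1$ that contain $e$ are controlled by \eqref{hardy} and Proposition \ref{prop:e}. The tensor $h^+\otimes W$ is even. The odd part of $h\otimes b$ is $h^+\otimes b^-+h^-\otimes b^+$, which is at most $C\varpi(|h^+|+\varpi|h^-|)$. Since $r^{-3/4}\varpi\le1$, Lemma \ref{lem:decay} gives the first bound.

For $\bT_2$, the H\"older and Sobolev inequalities give
\[
\big\|r^{-3/4}\mathbf 1_{r>a}|f_1||f_2|\big\|\le Ca^{-1/4}\|\nabla f_1\|\,\|\nabla f_2\| .
\]
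By Lemma \ref{lem:lin}, the products of $e$ and $h$ contribute $a^{-1/4}\cdot a\eps\cdot a^{1/2}$. The odd part of $h\otimes h$ consists of products of $h^+$ and $h^-$, which contribute $a^{-1/4}\cdot a^{1/2}\eps\cdot a^{3/2}$. By \eqref{hardy}, the term $h^-\otimes W$ contributes $a^{3/2}\eps$.

The last bound follows from $\|e\|_{L^4}^2\le C\|e\|^{1/2}\|\nabla e\|^{3/2}$.
\end{proof}

By \eqref{keq} and \eqref{Keq},
\begin{equation}\label{eeq}
\ddt(e,\phi)_\vr+(\nabla e,\nabla\phi)=\int\bT:\nabla\phi\quad(\phi\in\cV),\qquad e(0)=0 .
\end{equation}
We continue $e$ to $t>T$ as the energy solution of \eqref{eeq}. Take the Laplace transform and test with $\phi_\lambda\xi$. Since $\langle e\rangle_{\partial B}=\langle e\rangle_B=e_B$ and $m-m_f=6\pi a(\tau-a^2/3)$, identity \eqref{faxen} gives
\begin{equation}\label{eB}
P(s)\,\hat e_B(s)=\mathcal N(s),\qquad \mathcal N(s)\cdot\xi:=\frac1{6\pi a}\int_{r>a}\hat\bT^-(s):\nabla\phi_\lambda\xi .
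\end{equation}
Here we used that $\nabla\phi_\lambda$ is odd and vanishes in $B$. The function $r^{-5/4}(1+r)^{-2}$ belongs to $L^2(\R^3)$, so \eqref{phibounds} implies
\begin{equation}\label{Nbound}
|\mathcal N|\le C(1+a|\lambda|)\big\|r^{-3/4}\mathbf 1_{r>a}(\hat\bT_1^-+\hat\bT_2^-)\big\|+Ca^{-1/2}(1+a|\lambda|)^{1/2}\|\hat\bT_3\| .
\end{equation}

\begin{proposition}\label{prop:eB}
We have $\|e_B\|_{L^2_t}\le Ca\eps$.
\end{proposition}

\begin{proof}
Divide \eqref{Nbound} by $|P|$ and take the $L^2$ norm on $\re s=1$. By \eqref{P}, Plancherel's theorem and Lemma \ref{lem:T}, the first term contributes $Ca\eps$. In the second, the multiplier is at most $Ca^{-1/2}(1+\tau|s|)^{-3/4}$, and its $L^4$ norm is at most $Ca^{-1/2}\tau^{-1/4}$. The Hausdorff--Young inequality for Hilbert-valued functions bounds the $L^4$ norm of $\|\hat\bT_3\|$ by $Ca^2\eps^2$. The second term thus contributes $Ca^{3/2}\eps^2\tau^{-1/4}\le Ca^{3/2}\eps$.
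\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Put $V^0=c+K_B$. On $(0,T)$ we have $V=V^0+e_B$, and for $t>T$ we define $V$ by this formula. The means of $h$ over $\partial B$ and $B$ are $V^0-\langle\tv\rangle_{\partial B}$ and $V^0-\langle\tv\rangle_B$. We take the Laplace transform of \eqref{heq}, test with $\phi_\lambda\xi$ and apply \eqref{faxen}:
\[
\Big(\tau-\frac{a^2}3\Big)(s\hat V^0-V_\ini)+(1+a\lambda)\big(\hat V^0-\langle\hat\tv\rangle_{\partial B}\big)+\frac{a^2s}3\big(\hat V^0-\langle\hat\tv\rangle_B\big)=\hat g+\frac1{6\pi a}\int H\zeta^+ .
\]
Add \eqref{eB} and subtract \eqref{M} with $Y=X$. The result is
\begin{equation}\label{residual}
P\big(\hat V-\widehat{\cM[X]}\big)=\mathcal N+(1+a\lambda)\hat\rho_1+\hat\rho_2+\rho_3(s),
\end{equation}
where
\begin{gather*}
\rho_1=\langle\tv\rangle_{\partial B}-v_6[X],\qquad
\rho_2=\frac{a^2}3\ddt\langle\tv\rangle_B-\frac{a^2}9\ddt v_{10}[X]-\frac{2a^2}9D_tv[X],\\
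\rho_3=\frac1{6\pi a}\int H\zeta^+-\frac{a^2}3\langle\zeta^+\rangle_B .
\end{gather*}
Taylor's formula gives $\rho_1=O(a^4)$. On $(0,T)$, both time derivatives in $\rho_2$ equal $D_tv[X]+O(|W|+a^2)$, and $\rho_2=0$ afterwards. Together with Proposition \ref{prop:e} and \eqref{zeta}, this gives
\begin{equation}\label{rho}
\|\rho_1\|_{L^2_t}+\|\rho_2\|_{L^2_t}\le Ca^2\eps,\qquad |\rho_3|\le Ca^2\tau .
\end{equation}
The $L^2$ norm of $1/P$ on $\re s=1$ is at most $C\tau^{-1/2}$, and $a^2\tau^{1/2}\le Ca\eps$. Dividing \eqref{residual} by $P$ and using Proposition \ref{prop:eB}, we conclude that
\begin{equation}\label{consist}
\|V-\cM[X]\|_{L^2(0,T)}\le Ca\eps .
\end{equation}
Lemma \ref{lem:stab} and Proposition \ref{prop:e} complete the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Take $\eps=a^2$, and put $f=\frac29(\vr-1)(\fg-D_tv[X])$ on $(0,T)$. On this interval the time derivatives of $v_6[X]$ and $v_{10}[X]$ equal $D_tv[X]+O(|W|+a^2)$. Also $|V_\ini-v_6(0,X_\ini)|\le Ca^2$ by \eqref{trace} and Assumption \ref{ass}. Therefore \eqref{M} gives
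\[
P\big(\widehat{\cM[X]}-\widehat{v_6[X]}\big)=a^2\hat f+\hat\rho_4+\rho_5,\qquad \|\rho_4\|_{L^2_t}+|\rho_5|\le Ca^4,
\]
with a constant $\rho_5$. After division by $P$, the last two terms are $O(a^3)$ in $L^2$. The function $f$ has bounded variation, so $|\hat f|\le C/|s|$. Since $|P^{-1}-1|\le C\min\{1,a|\lambda|\}$, the $L^2$ norm of $(P^{-1}-1)\hat f$ is at most $Ca|\log a|^{1/2}$. The claim now follows from \eqref{consist}.

(ii) Take $\eps=1$. Dominated convergence in \eqref{M} gives $\cM[X_0]\to\dot X_0$ in $L^2(0,T)$. By Lemma \ref{lem:stab}, $Y\to X_0$ in $H^1(0,T)$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{The First Correction}\label{sec:corr}

We now fix $v$, $T$ and $M$, and let $a\to0$ along a sequence. All other data may depend on $a$, subject to \eqref{par} and Assumption \ref{ass}. Put $S=V-v_6[X]$, and assume that
\begin{equation}\label{conv}
X\to X_0\ \text{ in }H^1(0,T),\qquad S/\eps\rightharpoonup\bar S\ \text{ in }L^2(0,T),\qquad a^2/\eps\to\theta .
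\end{equation}
The last two conditions always hold along a subsequence. For a fixed $X_\ini$, Corollary \ref{cor} gives all three in the following cases.
\begin{enumerate}
\item[(i)] Fixed density: $\eps=a^2$, $\theta=1$, $\dot X_0=v[X_0]$ and $\bar S=\frac29(\vr-1)(\fg-D_tv[X_0])$.
\item[(ii)] Fixed relaxation time: $\eps=1$, $\theta=0$ and $\bar S=\dot X_0-v[X_0]$.
\end{enumerate}

\subsection{Target system}
Set
\[
b_0(t,y)=v(t,X_0+y)-v[X_0],\qquad W_0=\dot X_0-v[X_0],\qquad E=\tfrac12(\nabla v+\nabla v^\top)[X_0].
\]
By Lemma \ref{lem:W}, the function $W_0$ is bounded. Also $\theta W_0=0$, because $\|W\|_{L^2(0,T)}\le C\eps$. The limit disturbance is the solenoidal solution of
\begin{equation}\label{z}
\pt z+(b_0-W_0)\cdot\nabla z+z\cdot\nabla b_0-\Delta z+\nabla q=6\pi\bar S\,\delta_0+\frac{20\pi}3\theta\Div(E\delta_0),\qquad z(0)=0 .
\end{equation}
This is the Navier--Stokes system linearized at $v$, written in the frame of $X_0$.

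We give \eqref{z} its meaning by writing $z=z_0+z_1$. The field $z_0$ solves the problem without the two convective terms. That is, $\hat z_0$ is the convolution of $\cO_\lambda$ with the Laplace transform of the source. By \eqref{oseen}, both $z_0^+$ and $\varpi z_0^-$ belong to $L^2L^2$, and $z_0^-=0$ if $\theta=0$. The field $z_1$ is the unique solenoidal solution in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ of
\begin{equation}\label{z1}
\pt z_1-\Delta z_1+\nabla q=-\Div\bT_0,\qquad \bT_0=z\otimes b_0+b_0\otimes z-(z_1+z_0^+)\otimes W_0,\qquad z_1(0)=0 .
\end{equation}
This is a linear problem with bounded coefficients and a source in $L^2(0,T;H^{-1})$.

\begin{lemma}\label{lem:U}
Let $\eta_\delta$ be a standard even mollifier. The limit $\cU=\lim_{\delta\to0}\int\eta_\delta z_1\,dy$ exists in $L^2(0,T)$. It is the restriction to $(0,T)$ of the function given by
\begin{equation}\label{U}
\hat\cU(s)\cdot\xi=\int\hat\bT_0^-(s):\nabla\cO_\lambda\xi .
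\end{equation}
\end{lemma}

\begin{proof}
As in Lemma \ref{lem:T}, we have $r^{-3/4}\bT_0^-\in L^2L^2$. Extend $\bT_0$ by zero, and continue $z_1$ as a solution of the Stokes system. Then
\[
(\hat z_1,\eta_\delta\xi)=\int\hat\bT_0^-:(\eta_\delta*\nabla\cO_\lambda)\xi .
\]
By \eqref{oseen}, $|\eta_\delta*\nabla\cO_\lambda|\le Cr^{-2}(1+r)^{-2}$, uniformly in $s$ and in $\delta\le1$. We conclude by dominated convergence, first in $y$ and then on the line $\re s=1$.
\end{proof}

\subsection{Singular limit}
Let $\fR$ be the left side of \eqref{MR} minus its right side, evaluated on the true trajectory $X$. Thus, as a distribution on $(0,T)$,
\[
\fR=(1+aD^{1/2}+\tau\pt)(V-\cM[X]).
\]
The following is the precise form of Theorem \ref{thm:corr}.

\begin{theorem}\label{thm:full}
Assume \eqref{conv}. Then
\[
\frac{\varpi\,w}{a\eps}\rightharpoonup\varpi z\ \text{ in }L^2((0,T)\times\R^3),\qquad \frac{\fR}{a\eps}\to\cU\ \text{ in }\mathcal D'(0,T).
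\]
If $\cU$ does not vanish identically, then $\liminf\,(a\eps)^{-1}\|\dot X-\dot Y\|_{L^2(0,T)}>0$.
\end{theorem}

\begin{proof}
The limits will be identified uniquely, so we may pass to subsequences. Below $\re s=2$. On this line the Laplace transform is a bounded map on our weighted $L^2$ spaces, for each $s$. In Step 1 the constants may depend on $s$ and on the test function.

\smallskip
\emph{Step 1: the limit of $h$.}
By Lemma \ref{lem:decay}, the fields $h^+/(a\eps)$ and $\varpi h^-/(a\eps)$ converge weakly in $L^2L^2$. We claim that their limits on $(0,T)$ are $z_0^+$ and $\varpi z_0^-$. Let $\psi=\cO_\lambda*\varphi$ with $\varphi\in C_c^\infty(\R^3\setminus\{0\})$, so that $\Lambda^\pm(\psi)=(\hat h^\pm,\varphi)$.

The field $\psi^+-\phi_\lambda\psi(0)-L(\psi^+-\psi(0))$ is bounded and vanishes on $B$, and $\{\psi^+-\psi(0)\}=O(a^2)$. From \eqref{ext}, \eqref{loc}, \eqref{faxen}, \eqref{zeta} and Lemma \ref{lem:lin} we obtain
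\begin{equation}\label{even}
\Lambda^+(\psi)=6\pi a\,\psi(0)\cdot\langle\hat h\rangle_{\partial B}+O(a^2\eps).
\end{equation}
The functions $\langle h\rangle_{\partial B}/\eps$ are bounded in $L^2_t$. On $(0,T)$ we have $\langle h\rangle_{\partial B}=S-e_B-\rho_1$. Hence they converge weakly to an extension of $\bar S$.

If $\theta=0$, the odd part tends to zero by Lemma \ref{lem:decay}. Let $\theta>0$. Then $\tau\le Ca^2$, so $\vr$ is bounded. Write $\nabla\psi(0)y=Ay+\Omega\times y$ with $A$ symmetric. The field
\[
\psi^--\Sigma_A-L(\Omega\times y)-L(\psi^--\nabla\psi(0)y)
\]
vanishes on $B$ and is $O(a)$ on $B_{2a}$. By \eqref{ext} and \eqref{zeta}, the value of $\Lambda^-$ on it is $O(a^5)$. By \eqref{loc}, the same is true for $L(\psi^--\nabla\psi(0)y)$. The field $L(\Omega\times y)$ belongs to $\cV$, so \eqref{heq} and \eqref{hardy} give
\[
\Lambda^-(L(\Omega\times y))=(\zeta^-,L(\Omega\times y))-(\vr-1)\int_B\big(s\hat K^--k^-(0)\big)\cdot(\Omega\times y)=O(a^5).
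\]
It remains to compute $\Lambda^-(\Sigma_A)$. We have $|(\hat h^-,\Sigma_A)|\le Ca^{3/2}\cdot a^{5/2}$. On $\partial B$, the field $h^-$ is a rotation minus $\nabla\tv(t,0)y+O(a^3)$. Rotations do not contribute to the right side of \eqref{strain}. Therefore
\begin{equation}\label{odd}
\Lambda^-(\psi)=-\frac{20\pi}3a^3A:\nabla\hat\tv(s,0)+O(a^4).
\end{equation}
Divide \eqref{even} and \eqref{odd} by $a\eps$. In the limit we find
\[
6\pi\,\psi(0)\cdot\hat{\bar S}-\frac{20\pi}3\theta\,\hat E:\nabla\psi(0)=(\hat z_0,\varphi),
\]
with certain extensions of $\bar S$ and $E$ beyond $T$. By causality the extensions do not affect $z_0$ on $(0,T)$. This proves the claim.

\smallskip
\emph{Step 2: the limit of $e$.}
By Proposition \ref{prop:e}, $e/(a\eps)$ converges weakly in $L^2(0,T;H^1)$ to some $e_\infty\in L^\infty(0,T;L^2)$. The coefficients converge strongly: $b/\varpi\to b_0/\varpi$ uniformly, and $W\to W_0$ in $L^2(0,T)$ with a uniform bound. Hence $\bT_1/(a\eps)$ converges weakly in $L^2L^2$ to the tensor $\bT_0$ of \eqref{z1}, with $e_\infty$ in place of $z_1$.

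We have $\bT_2+\bT_3=w\otimes w-h^-\otimes W$. On compact subsets of $\R^3\setminus\{0\}$, the norm of $w$ in $L^2L^2$ is $O(a\eps)$, and $\|h^-\otimes W\|_{L^2L^2}\le Ca^{3/2}\eps$. So $(\bT_2+\bT_3)/(a\eps)\to0$ in $L^1$ on these sets. Passing to the limit in \eqref{eeq}, we see that $e_\infty$ satisfies \eqref{z1} for solenoidal test functions in $C_c^\infty(\R^3\setminus\{0\})$.

These test functions are dense among the solenoidal fields in $H^1$. Indeed, let $\psi\in C_c^\infty(\R^3)$ be solenoidal. Then $\cP\psi$ vanishes near the origin, and $\|\psi-\cP\psi\|_{H^1}\le C_\psi a^{1/2}$ by Lemma \ref{lem:piola}. Uniqueness for \eqref{z1} now gives $e_\infty=z_1$, which proves the first assertion.

\smallskip
\emph{Step 3: the force.}
By Step 2 and Lemma \ref{lem:T}, $r^{-3/4}\bT_1^-/(a\eps)\rightharpoonup r^{-3/4}\bT_0^-$ in $L^2L^2$. By Lemma \ref{lem:phi} and dominated convergence,
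\[
r^{3/4}\nabla\phi_\lambda/(6\pi a)\to r^{3/4}\nabla\cO_\lambda\qquad\text{in }L^2(\R^3).
\]
By \eqref{Nbound} and Lemma \ref{lem:T}, the contributions of $\bT_2$ and $\bT_3$ to $\mathcal N(s)/(a\eps)$ are $O(a^{1/4})$ and $O(a^{1/2})$. Comparing \eqref{eB} with \eqref{U}, we obtain $\mathcal N(s)/(a\eps)\to\hat\cU(s)$.

The other terms on the right of \eqref{residual} are $O(a^2\eps)$ for each $s$, by \eqref{rho}. The whole right side is bounded by $Ca\eps(1+|\lambda|)$ on $\re s=2$. By causality, its inverse Laplace transform equals $\fR$ on $(0,T)$. Dominated convergence in the inversion formula gives $\fR/(a\eps)\to\cU$ in $\mathcal D'(0,T)$.

Finally, suppose that $\|\dot X-\dot Y\|_{L^2(0,T)}=o(a\eps)$ along a subsequence. Then $V-\cM[X]=o(a\eps)$ in $L^2(0,T)$ by Lemma \ref{lem:stab}. Hence $\fR/(a\eps)\to0$ in $\mathcal D'(0,T)$, and $\cU=0$.
\end{proof}

\begin{remark}
The Basset term in \eqref{MR} is $-aD^{1/2}S=-a\eps D^{1/2}\bar S+o(a\eps)$ in $\mathcal D'(0,T)$. The true history term at this order is therefore $a\eps(\cU-D^{1/2}\bar S)$. For unbounded linear flows $v$, the point-force case of \eqref{z} is the outer problem from which lift forces are computed formally in \cite{Saf,CMM}. Such flows, walls and infinite time intervals are not covered here.
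\end{remark}

\subsection{A fluid at rest and optimality of the rate}
Let $v=0$, so that $b_0=0$, $E=0$ and $W_0=\dot X_0$. Denote by $\bP_\kappa$ the orthogonal projection onto $\kappa^\perp$. For each spatial frequency $\kappa$, problem \eqref{z1} is an ordinary differential equation. The Fourier transform of $z_1$ is
\[
6\pi\int_0^t\exp(-|\kappa|^2(t-t'))\Big(\exp\big(i\kappa\cdot(X_0(t)-X_0(t'))\big)-1\Big)\bP_\kappa\bar S(t')\,dt' .
\]
Only the even part contributes to $\cU$, and we find
\begin{equation}\label{rest}
\cU(t)=-\frac3{4\pi^2}\int_0^t\!\!\int_{\R^3}\exp(-|\kappa|^2(t-t'))\Big(1-\cos\big(\kappa\cdot(X_0(t)-X_0(t'))\big)\Big)\bP_\kappa\bar S(t')\,d\kappa\,dt' .
\end{equation}
The inner integral converges absolutely and is $O((t-t')^{-1/2}|\bar S(t')|)$, since $X_0$ is Lipschitz. Formula \eqref{rest} is a rigorous counterpart of the history forces of \cite{San,LB}.

Take now $\tau=\eps=1$, $g=V_\ini=\xi\ne0$ and $\zeta=L\xi$, with $M$ large. By Corollary \ref{cor}(ii), $\dot X_0=\bar S=\xi$. By symmetry $\cU$ is parallel to $\xi$, and
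\[
\xi\cdot\cU(t)=-\frac3{4\pi^2}\int_0^t\!\!\int_{\R^3}\exp(-|\kappa|^2t')\big(1-\cos(t'\kappa\cdot\xi)\big)|\bP_\kappa\xi|^2\,d\kappa\,dt'<0\qquad(t>0).
\]
By Theorem \ref{thm:full}, the rate $a\eps$ in Theorem \ref{thm:main} cannot be improved. This completes the proof of Theorem \ref{thm:corr}.

The last expression does not depend on $T$, so we may let $t\to\infty$ in it. Monotone convergence and polar coordinates give
\[
\xi\cdot\cU(t)\to-\frac3{4\pi^2}\cdot\frac\pi2|\xi|^3\cdot2\pi\int_{-1}^1(1-\mu^2)|\mu|\,d\mu=-\frac38|\xi|^3 .
\]
This is the coefficient in Oseen's drag law $6\pi a|\xi|(1+\frac38a|\xi|)$.

\appendix
\section{Proof of Proposition \ref{prop:REI}}\label{app}

For a fixed $a$, the velocity $V$ is bounded by \eqref{energy}. Hence $\tv$ and $\beta$ are Lipschitz in time with values in $H^1$. In the moving frame, the equation for the background flow reads
\begin{equation}\label{veq}
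(\pt\tv,\phi)+(\nabla\tv,\nabla\phi)=\cB(\tv-V,\phi,\tv)\qquad(\phi\in\cV).
\end{equation}
Since $\tv+\beta=c$ on $B$, we have
\begin{equation}\label{inertia}
(\pt(\tv+\beta),\phi)_\vr=(\pt\tv,\phi)+(\pt\beta,\phi)+(m-m_f)\dot c\cdot\phi_B .
\end{equation}
Also $\cB(w,\phi,c)=0$, because $w$ is solenoidal and $c$ does not depend on $y$. Therefore
\[
\cB(\tu-V,\phi,\tu)-\cB(\tv-V,\phi,\tv)=\cB(\tu-V,\phi,w)+\cB(w,\phi,b)=\int\bT:\nabla\phi .
\]
Subtracting \eqref{veq} from \eqref{weak} and using \eqref{inertia} gives \eqref{keq}.

For \eqref{REI}, put $U=\tv+\beta+K$, so that $e=\tu-U$. This field belongs to $H^1(0,T;\cH)\cap L^\infty(0,T;\cV)$. The right side of \eqref{weak} belongs to $L^{4/3}(0,T;\cV')$. Mollification in time then shows that $U$ is an admissible test function:
\[
\big[(\tu,U)_\vr\big]_0^t=\int_0^t\Big((\tu,\pt U)_\vr-(\nabla\tu,\nabla U)+\cB(\tu-V,U,\tu)+6\pi a\,g\cdot U_B\Big).
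\]
Subtract this from \eqref{energy} and add the identity $\frac12[\|U\|_\vr^2]_0^t=\int_0^t(U,\pt U)_\vr$. As $\tu-V$ is solenoidal, $\cB(\tu-V,U,\tu)=\cB(\tu-V,U,e)=-\cB(\tu-V,e,U)$. We obtain
\[
\tfrac12\big[\|e\|_\vr^2\big]_0^t+\int_0^t\|\nabla e\|^2\le\int_0^t\Big(6\pi a\,g\cdot e_B-(\pt U,e)_\vr-(\nabla U,\nabla e)+\cB(\tu-V,e,U)\Big).
\]
Insert \eqref{veq} and \eqref{inertia} with $\phi=e$. The trilinear terms combine to
\[
\cB(\tu-V,e,U)-\cB(\tv-V,e,\tv)=\cB(w+b-W,e,K+\beta)+\cB(w,e,b),
\]
and \eqref{REI} follows. \qed

\end{document}
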